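# The tautological Chow ring of a very general Jacobian

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all relations, modulo rational equivalence, among the tautological classes on the Jacobian of a very general pointed curve. They are exactly Polishchuk's relations. The only geometric non-vanishing input is Kerr's theorem on exterior products of zero-cycles. We also treat curves without a base point, and prove the van der Geer–Kouvidakis dimension formula for Polishchuk's universal ring.

## 1. The problem and the results

Chow groups have rational coefficients. Let $(C,o)$ be a smooth projective pointed complex curve of genus $g\ge2$, with canonical class $K$, Jacobian $J$ and Abel map $\iota(c)=[c-o]$. Let $\theta$ be the symmetric polarization class and $m$ the addition map. Put
$$\ell=m^*\theta-\mathrm{pr}_1^*\theta-\mathrm{pr}_2^*\theta,\qquad L=(\iota\times\mathrm{id})^*\ell\in CH^1(C\times J).$$
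Write $CH^i_{(j)}(J)$ for the subspace on which $[k]^*=k^{2i-j}$, and call $j$ the *level*. With $\pi:C\times J\to J$ the projection, define
$$x_s=-\frac{\pi_*(L^{s+2})}{(s+1)(s+2)}\in CH^{s+1}_{(s)}(J),\qquad y_s=\pi_*(\iota^*\theta\cdot L^s)\in CH^s_{(s)}(J).$$
Thus $x_0=\theta$ and $y_0=g$. Up to nonzero scalars, these are Polishchuk's classes $p_{s+1}$ and $q_s$. They generate the *tautological ring* $T(C,o)$. By [P2], this is the smallest subalgebra containing $[\iota(C)]$ that is stable under the Fourier transform and all $[k]^*$.

Let $P=\mathbb Q[x_0,x_1,\dots;y_1,y_2,\dots]$ be the polynomial ring, graded by codimension and level, and let $\mathrm{ev}:P\to T(C,o)$ be evaluation. With $y_0=g$, Polishchuk's operator is
$$\Lambda=\sum_{s\ge0}y_s\partial_{x_s}-\frac12\sum_{s,t\ge0}\frac{(s+t+1)(s+t+2)}{(s+1)(t+1)}x_{s+t}\partial_{x_s}\partial_{x_t}-\sum_{s\ge0,\,t\ge1}\frac{t}{s+1}y_{s+t}\partial_{x_s}\partial_{y_t}.$$
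It preserves $\ker(\mathrm{ev})$. Hence this kernel contains
$$I_g=\sum_{k\ge0}\Lambda^k(P^{>g}),$$
where $P^{>g}$ is the part of codimension greater than $g$.

**Problem.** For very general $(C,o)$, are these all the relations, and what is $T(C,o)$?

Here *very general* means that the moduli point lies on no proper closed subvariety of $M_{g,1}$ defined over $\bar{\mathbb Q}$.

### Previous results

Beauville [B] proved finite generation modulo algebraic equivalence. Polishchuk found the relations in that setting and conjectured that they are complete [P1]. He then lifted them to rational equivalence [P2]. The completeness question modulo rational equivalence appears in Yin's work [Y1].

The known lower bounds concern individual classes on a very general curve.

- Ceresa [C] showed that $x_1$ is not algebraically trivial for $g\ge3$. Following Fakhruddin and Ikeda, Voisin [V] obtained this for $x_s$ when $g\ge(s+1)(s+2)/2$.
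- Green and Griffiths [GG] showed that the Faber–Pandharipande cycle is nonzero for $g\ge4$. Yin [Y2] reproved this by degeneration.
- Yin showed that $x_{g-1}\neq0$; see [Y1, MY].

Modulo algebraic equivalence, Polishchuk's relations define the ring
$$R_g=P/\big(I_g+(y_1,y_2,\dots)\big).$$
Van der Geer and Kouvidakis conjectured a formula for its bigraded dimensions. Moonen [M] proved special cases and checked it in low genus.

I know of no determination of either $T(C,o)$ or $R_g$ for all $g$. This account of the literature is from memory.

### New results

Give $x_s$ and $y_s$ *weight* $s+1$. Let $p(g)$ count the partitions of $g$, and let $b(g)$ count the ordered pairs of partitions of total size $g$. Put
$$H(t,q,a)=\prod_{m\ge1}\frac1{(1-t^mq^{m-1})(1-a\,t^mq^{m-1})}.$$

**Theorem A.** *For very general $(C,o)$:*

1. *$\ker(\mathrm{ev})=I_g$.*
2. *The monomials of $P$ of weight at most $g$ form a basis of $T(C,o)$.*
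3. *$\dim T^{j+r}_{(j)}$ is the coefficient of $t^gq^ja^r$ in $H$. In particular $\dim T(C,o)=b(g)$, and the tautological zero-cycles form a space of dimension $p(g)$.*

*The same holds for some pointed curve defined over a field of transcendence degree $g-1$ over $\mathbb Q$.*

The class $L_{\rm can}=L-\pi^*y_1/(g-1)$ is the normalization of $L$ with $\pi_*(K L_{\rm can})=0$. It does not depend on $o$. Let $T(C)$ be the algebra generated by all $\pi_*(L_{\rm can}^n)$ and $\pi_*(KL_{\rm can}^n)$.

**Theorem B.** *For very general $C$, $\dim T(C)^{j+r}_{(j)}$ is the coefficient of $t^gq^ja^r$ in $(1-tq)H$. In particular $\dim T(C)=b(g)-b(g-1)$, and its zero-cycles form a space of dimension $p(g)-p(g-1)$.*

**Theorem C.** *$\dim (R_g)^i_{(j)}$ is the number of partitions of $i$ into exactly $i-j$ parts, each at most $g+1-i$.*

Theorem C is the van der Geer–Kouvidakis formula. The $y_s$ with $s\ge1$ are algebraically trivial, so the formula bounds the tautological ring modulo algebraic equivalence for every curve. Polishchuk's original conjecture is equivalent to this bound being attained by a very general curve. **I do not prove that algebraic-equivalence statement.**

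### Method

Kerr [K] detects exterior products of zero-cycles by spreading out factors with independent fields of definition. We degenerate $C$ to a chain of elliptic curves, as Yin did for individual classes. Every tautological class then becomes a linear combination of exterior products, which Kerr's theorem shows to be linearly independent. Their coefficients turn out to be differential polynomials in two functions. Counting these gives a lower bound that matches an upper bound from $\mathfrak{sl}_2$.

## 2. Polishchuk's relations

We recall the proof of Polishchuk's result to fix the normalizations.

**Lemma 1.** *For every $(C,o)$, the operator $\Lambda$ preserves $\ker(\mathrm{ev})$.*

*Proof.* Put $\kappa=\iota^*\theta$ and
$$G=(\iota\times\iota)^*\ell=[o\times C]+[C\times o]-[\Delta].$$
Restriction to the diagonal gives $2\kappa=K+2o$, and so $G^2=-2\Delta_*\kappa$. Also $o\cdot L=0$. In particular, $y_s=\frac12\pi_*(KL^s)$ for $s\ge1$.

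Define $\mu_k:C\times J\to J$ by $\mu_k(c,a)=a+k\iota(c)$. Under base change by $\mu_k$, the class $L$ becomes $L+kG$, by biadditivity of $\ell$. Expanding, and omitting pullback symbols, we get
$$\mu_k^*x_s=x_s+kA_s+k^2\kappa L^s,\qquad \mu_k^*y_t=y_t+kB_t,$$
where
$$A_s=\frac{L^{s+1}-o\cdot\pi_*L^{s+1}}{s+1},\qquad B_t=t\,(o\cdot y_{t-1}-\kappa L^{t-1}).$$
These satisfy
$$A_sA_t=\frac{L^{s+t+2}}{(s+1)(t+1)},\qquad A_sB_t=-\frac t{s+1}\kappa L^{s+t},\qquad B_sB_t=0.$$
By Taylor's formula, $\mathrm{ev}(\Lambda F)$ is the coefficient of $k^2$ in the polynomial $\pi_*\mu_k^*\mathrm{ev}(F)$. ∎

## 3. The upper bound

**Proposition 2.** *The monomials of weight at most $g$ span $P/I_g$.*

*Proof.* Let $e$ be multiplication by $x_0$ and let $f=\Lambda$. The formula for $\Lambda$ shows that $h=[e,f]$ acts by $2r+j-g$ on monomials of level $j$ and degree $r$ in the $x$'s. Thus $(e,f,h)$ is an $\mathfrak{sl}_2$-triple preserving the level.

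Since $e$ and $h$ preserve $P^{>g}$, the commutation relations show that $I_g$ is a submodule. The quotient $P/I_g$ is finite-dimensional.

Fix $j$ and put $N=g-j$. Filter $P_{(j)}$ by the number of factors other than $x_0$. This is an increasing filtration by submodules. Its $n$-th graded piece is $\mathbb Q[x_0]\otimes U_n$, where $U_n$ is spanned by the level $j$ monomials with $n$ factors from $\{x_s,y_s:s\ge1\}$.

The finite-dimensional space $U_n$ has its own $\mathfrak{sl}_2$-action, given by
$$e_0=\sum_{s\ge1}x_s\partial_{y_s},\qquad f_0=\sum_{s\ge1}y_s\partial_{x_s},\qquad h_0=[e_0,f_0].$$
On $1\otimes U_n$, the second-order terms of $\Lambda$ lower the filtration. So in the graded piece, $f$ acts on $1\otimes U_n$ as $f_0$, and $h$ acts as $h_0+n-N$.

Let $M$ be the Verma module with basis $v,ev,e^2v,\dots$, where $fv=0$ and $hv=(n-N)v$. The map
$$\mathbb Q[x_0]\otimes U_n\to U_n\otimes M,\qquad x_0^au\mapsto e^a(u\otimes v)$$
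is equivariant. By triangularity it is an isomorphism, and it identifies $\bigoplus_{a\le d}x_0^aU_n$ with $U_n\otimes\langle v,\dots,e^dv\rangle$.

A homomorphism from $U_n\otimes M$ to a finite-dimensional module $W$ is the same as a homomorphism $M\to\operatorname{Hom}(U_n,W)$. The latter is zero if $n>N$, and otherwise kills $e^av$ for $a>N-n$.

Hence the $n$-th graded piece of $(P/I_g)_{(j)}$ is spanned by monomials $x_0^au$ with $a+n\le N$. Their weight is $j+a+n\le g$. ∎

## 4. The lower bound

### 4.1. Exterior products

Fix an elliptic curve $E/\bar{\mathbb Q}$. Take $z_1=0$, a nontorsion point $z_2\in E(\bar{\mathbb Q})$, and points $z_3,\dots,z_g\in E(\mathbb C)$ that are algebraically independent over $\bar{\mathbb Q}$. In $CH^1(E)$ put
$$\epsilon=[0],\qquad u_n=[0]-[z_n].$$
Kerr's theorem [K, Theorem 1 and Example 2] states in this case that
$$u_g\times\cdots\times u_2\ne0\quad\text{in }CH_0(E^{g-1}).\tag{1}$$
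For $g=2$ this just says that $z_2$ is nontorsion.

For everything except the transcendence degree claim, one may instead take all of $z_2,\dots,z_g$ independent. Then (1) has a short proof. Up to sign, the spread of the cycle is the exterior power of $\Delta-E\times0$, which acts as the identity on $H^0(E^{g-1},\Omega^{g-1})$. If the cycle vanished, its spread would be equivalent to a cycle supported over a divisor of the base, and would act as zero.

For a word $\omega=\omega_g\cdots\omega_1$ in the letters $Y,X,D$, define $c_\omega\in CH(E^g)$ to be the exterior product whose factor number $n$ is $1$, $\epsilon$ or $u_n$, according as $\omega_n$ is $Y$, $X$ or $D$.

**Lemma 3.** *The classes $c_\omega$ with $\omega_1\ne D$ are linearly independent.*

*Proof.* The operator $[2]^*$ acts on $1,\epsilon,u_n$ by $1,4,2$. Applying it on each factor separately, we see that the $c_\omega$ lie in distinct joint eigenspaces. So it suffices to show that each is nonzero.

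Restrict to a point in the factors carrying $1$, and push forward along the factors carrying $\epsilon$. The result is a subproduct of (1), hence nonzero. ∎

### 4.2. Tautological classes of a chain

For a one-cycle $Z$ on a principally polarized abelian variety and $s\ge0$, put
$$x_s(Z)=-\frac{\mathrm{pr}_{2*}(\mathrm{pr}_1^*Z\cdot\ell^{s+2})}{(s+1)(s+2)},\qquad y_s(Z)=\mathrm{pr}_{2*}(\mathrm{pr}_1^*(\theta Z)\cdot\ell^s).$$
This defines $F(Z)$ for every $F\in\tilde P=P[y_0]$, where $y_0$ is now a variable. Define cycles $Z_n$ on $E^n=E\times E^{n-1}$, with the product polarization, by
$$Z_0=0,\qquad Z_n=[E\times0]+\{z_n\}\times Z_{n-1}.$$

On $E$ we have $x_0([E])=\epsilon$ and $y_0([E])=1$, and the higher classes vanish. Over the second summand of $Z_n$, the class $\ell$ restricts to $u_n+\ell_{E^{n-1}}$. Since $u_n^2=0$, it follows that
$$\begin{aligned}x_0(Z_n)&=x_0(Z_{n-1})+\epsilon,& x_s(Z_n)&=x_s(Z_{n-1})+s\,u_n\,x_{s-1}(Z_{n-1}),\\ y_0(Z_n)&=y_0(Z_{n-1})+1,& y_s(Z_n)&=y_s(Z_{n-1})+s\,u_n\,y_{s-1}(Z_{n-1})\end{aligned}$$
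for $s\ge1$. For $x_0$ we used that $\ell$ is numerically trivial on the fibres of $\mathrm{pr}_2$.

Let $\sigma$ be the substitution $y_0\mapsto y_0+1$. Let $\delta$ be the derivation of $\tilde P$ with $\delta x_s=sx_{s-1}$ and $\delta y_s=sy_{s-1}$. As $\epsilon^2=\epsilon u_n=u_n^2=0$, Taylor's formula gives
$$F(Z_n)=1\times(\sigma F)(Z_{n-1})+\epsilon\times(\partial_{x_0}\sigma F)(Z_{n-1})+u_n\times(\delta\sigma F)(Z_{n-1}).$$
Iterating, we obtain
$$F(Z_g)=\sum_{|\omega|=g}\langle\omega,F\rangle\,c_\omega,\tag{2}$$
where $\langle\emptyset,F\rangle=F(0)$ and
$$\langle Y\omega,F\rangle=\langle\omega,\sigma F\rangle,\quad\langle X\omega,F\rangle=\langle\omega,\partial_{x_0}\sigma F\rangle,\quad\langle D\omega,F\rangle=\langle\omega,\delta\sigma F\rangle.$$

### 4.3. The coefficients are differential polynomials

Record a linear functional on $\tilde P$ by applying it coefficientwise to
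$$\Theta=\exp\sum_{s\ge0}(\xi_sx_s+\tau_sy_s),$$
where the $\xi_s,\tau_s$ are new variables. Define a derivation $\partial$ by $\partial\xi_s=(s+1)\xi_{s+1}$ and $\partial\tau_s=(s+1)\tau_{s+1}$. Then
$$\sigma\Theta=e^{\tau_0}\Theta,\qquad\partial_{x_0}\Theta=\xi_0\Theta,\qquad\delta\Theta=\partial\Theta.$$
Therefore $\langle\omega,\Theta\rangle=\omega(1)$, where the letters are read as the operators
$$Y=e^{\tau_0},\qquad X=\xi_0Y,\qquad D=Y\partial.$$
In particular, words with $\omega_1=D$ give the zero functional.

Let $\mathcal B=\mathbb Q[Y^{\pm1},\xi_0,\xi_1,\dots,\tau_1,\tau_2,\dots]$, graded by the exponent of $Y$, which we call the weight. Its weight $g$ part $\mathcal B_g$ is the graded dual of $P=\tilde P/(y_0-g)$.

Put $X_m=D^mX$ and $Y_m=D^mY$. By induction, for $m\ge1$,
$$\begin{aligned}Y_m&=Y^{m+1}\big(m!\,\tau_m+\text{a polynomial in }\tau_1,\dots,\tau_{m-1}\big),\\ X_m&=Y^{m+1}\big(m!\,\xi_m+\text{a polynomial in }\xi_0,\dots,\xi_{m-1},\tau_1,\dots,\tau_m\big).\end{aligned}$$
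Thus
$$\mathcal E=\mathbb Q[X_m,Y_m:m\ge0]$$
is a polynomial ring, and $\mathcal B=\mathcal E[Y^{-1}]$. Both $X_m$ and $Y_m$ have weight $m+1$. In the gradings dual to those of $P$, both have level $m$, and their $x$-degrees are $1$ and $0$.

The elements $\omega(1)$ with $|\omega|=g$ lie in $\mathcal E_g$. They span it, because multiplication by $X_m$ and by $Y_m$ are the operators $(\operatorname{ad}D)^mX$ and $(\operatorname{ad}D)^mY$. Lemma 3 and (2) now give
$$\{F\in P:F(Z_g)=0\}=\mathcal E_g^\perp.\tag{3}$$

### 4.4. Proof of Theorem A

Let $k$ be the algebraic closure of $\bar{\mathbb Q}(z_3,\dots,z_g)$. Take copies $E_g,\dots,E_1$ of $E$. For $n\ge2$, glue $z_n\in E_n$ to $0\in E_{n-1}$, and mark $0\in E_g$. This gives a stable pointed curve $C_0$ over $k$.

In an étale chart of $\overline M_{g,1}$, choose a smooth $k$-curve $B$ through $C_0$ transverse to each boundary branch. Over its local ring at $C_0$ we get a family with regular total space and smooth generic fibre $C_1$. The field $k(B)$ has transcendence degree $g-1$. The relative Jacobian is a principally polarized abelian scheme with special fibre $E^g$.

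The Abel map extends to the total space. Indeed, point blow-ups resolve it, and the exceptional curves are rational, so they are contracted in an abelian scheme.

If two local sections $c,c'$ meet the same component of $C_0$, then $\mathcal O(c-c')$ has multidegree zero. So the extended map embeds each $E_n$ as a translate of the corresponding factor of $E^g$. The marked point and the nodes determine these translations, and the image cycle is $Z_g$.

Specialization of Chow groups respects products, pullbacks and proper pushforwards [F, §20.3]. Hence a relation on $C_1$ gives $F(Z_g)=0$. Likewise, a relation on a very general pointed curve specializes to every smooth pointed curve. Field extensions cause no difficulty, since they are injective on rational Chow groups. By Lemma 1 and (3),
$$I_g\subseteq\ker(\mathrm{ev}_{\text{very general}})\subseteq\ker(\mathrm{ev}_{C_1})\subseteq\mathcal E_g^\perp.\tag{4}$$

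The monomials of $P$ of weight at most $g$ correspond bijectively to the monomials of $\mathcal E_g$: replace $x_s,y_s$ by $X_s,Y_s$, and multiply by the required power of $Y_0$. So Proposition 2 gives $\dim P/I_g\le\dim\mathcal E_g$.

All inclusions in (4) are therefore equalities, and the spanning monomials form a basis. Moreover,
$$T(C,o)^\vee\cong\mathcal E_g.\tag{5}$$
The Hilbert series of $\mathcal E$ is $H$. The codimension $g$ part of $T(C,o)$ is dual to the span of the monomials in the $X_m$ alone, and there are $p(g)$ of these. ∎

## 5. Proof of Theorem B

Let $\delta'$ be the derivation of $P$ obtained from $\delta$ by setting $y_0=g-1$. It is locally nilpotent, and $c=-y_1/(g-1)$ satisfies $\delta'c=-1$. Hence
$$\varphi(F)=\sum_{n\ge0}\frac{c^n}{n!}\,\delta'^nF$$
is a ring homomorphism projecting $P$ onto $\ker\delta'$.

Expand $L_{\rm can}=L+c$ binomially, using $\pi_*1=\pi_*L=0$ and $\frac12\deg K=g-1$. This gives
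$$-\frac{\pi_*(L_{\rm can}^{s+2})}{(s+1)(s+2)}=\mathrm{ev}\,\varphi(x_s),\qquad\tfrac12\pi_*(KL_{\rm can}^s)=\mathrm{ev}\,\varphi(y_s).$$
Thus $T(C)=\mathrm{ev}(\ker\delta')$.

By §4.3, the transpose of $\delta'$ is $D:\mathcal B_{g-1}\to\mathcal B_g$. So (5) yields
$$T(C)^\vee\cong\mathcal E_g/(\mathcal E_g\cap D\mathcal B_{g-1}).$$
Suppose $A\in\mathcal E$ is not divisible by $Y$, and $n\ge1$. Then
$$D(A/Y^n)=(Y\,DA-nY_1A)/Y^{n+1}\notin\mathcal E.$$
It follows that
$$T(C)^\vee\cong\mathcal E_g/D\mathcal E_{g-1}.$$

The derivation $D$ kills no nonconstant element of $\mathcal E$, as one sees from the variables of highest index. It raises weight and level by one and preserves $x$-degree. The formula follows. ∎

For $g=2,3,4$ the dimensions are $3,5,10$. The formula recovers the first appearance of the Ceresa class in genus $3$ and of the Faber–Pandharipande class in genus $4$.

## 6. Proof of Theorem C

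### 6.1. Reduction to invariant theory

By Theorem A, $R_g^\vee$ consists of the elements of $\mathcal E_g$ that do not involve $\tau_1,\tau_2,\dots$.

Regard $\mathcal E$ as the ring of polynomial functions of a pair of formal one-forms $X(w)\,dw$ and $Y(w)\,dw$, where
$$X(w)=\sum_m X_m\frac{w^m}{m!},\qquad Y(w)=\sum_m Y_m\frac{w^m}{m!}.$$
Where $Y_0\ne0$, use the coordinate $z=\int_0^wY(w)\,dw$. The Taylor homomorphism $e^{wD}$ turns $D$ into $d/dw$, and so turns $\partial$ into $d/dz$. Therefore
$$\frac{X(w)}{Y(w)}=\sum_{s\ge0}\xi_sz^s,\qquad Y(w)=Y_0\exp\sum_{s\ge1}\tau_sz^s.$$

Pullback by a reparametrization $w\mapsto w+O(w^2)$ preserves $Y_0$ and all $\xi_s$. A suitable reparametrization makes $Y(w)$ constant, that is, makes $\tau_s=0$ for all $s\geq1$. So $R_g^\vee$ is exactly the space of reparametrization invariants in $\mathcal E_g$. (These are Demailly's invariant jet differentials in dimension two.) Invariance can be tested with the vector fields $w^{s+1}\partial_w$ for $s\ge1$.

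Put
$$S=\mathbb Q[w_1,\dots,w_N],\qquad\mathrm{vol}=dw_1\wedge\dots\wedge dw_N,\qquad v_s=\sum_iw_i^{s+1}\partial_{w_i}.$$
On $(\mathbb Q[w]\,dw)^{\otimes N}\cong S$, the field $w^{s+1}\partial_w$ acts by
$$F\mapsto\sum_i\partial_{w_i}(w_i^{s+1}F).$$
This is the Lie derivative of $F\,\mathrm{vol}$ along $v_s$. Let $Q_N$ be the quotient of $S$ by the sum of the images of these operators for $s\ge1$.

A monomial of $\mathcal E_g$ of level $j$ has $N=g-j$ factors. Polarizing, we get for $0\le r\le N$
$$\dim(R_g)^{j+r}_{(j)}=\dim\,(Q_N)_j^{\mathfrak S_r\times\mathfrak S_{N-r}},\tag{6}$$
where the subscript $j$ denotes polynomial degree. All other pieces of $R_g$ vanish.

### 6.2. The character of $Q_N$

**Proposition 4.** *The graded $\mathfrak S_N$-character of $Q_N$ is $\prod_{s=1}^N(1-q^s)$ times that of $S$.*

As I recall, this is the character form of Wood's conjecture on the rational Steenrod algebra [W]. It is closely related to work of Feigin and Fuks [FF]. The following proof is self-contained.

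*Proof.* Write $i_s$ for contraction with $v_s$. For $m\ge0$ and $a\in\mathbb Z_{\ge0}^N$, let $\mathcal K(N,m,a)$ be the $S$-span of the forms
$$w^a\,i_{s_1}\cdots i_{s_k}\mathrm{vol},\qquad k\ge0,\quad s_1,\dots,s_k\ge m.$$
This is a subcomplex of the de Rham complex. That follows from Cartan's formula, the identity $[v_s,v_t]=(t-s)v_{s+t}$, and the fact that $v_s(w^a)\in w^aS$.

Each $w_i$ is a root of $\prod_l(T-w_l)$. Hence, with $\varepsilon_n$ the elementary symmetric polynomials,
$$v_{s+N}=\sum_{n=1}^N(-1)^{n-1}\varepsilon_n\,v_{s+N-n}.\tag{7}$$
Also $v_m,\dots,v_{m+N-1}$ are $S$-linearly independent, by Vandermonde. So the forms above with $m\le s_1<\dots<s_k\le m+N-1$ are an $S$-basis of $\mathcal K(N,m,a)$.

*Claim: the cohomology of $\mathcal K(N,m,a)$ is concentrated in degree $N$.*

We use induction on $N$, and for fixed $N$ induction on $m$. The case $N=0$ is trivial.

For $N\ge1$ and $m=0$, the complex is stable under $i_0$. The operator $di_0+i_0d$ is multiplication by the total degree in the $w_i$ and $dw_i$, which is at least $N$. So the complex is acyclic.

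We now pass from $m$ to $m+1$. For $0\le k\le N$, put $w^{a(k)}=w^aw_1\cdots w_k$ and consider the subcomplex
$$\mathcal K_k=\mathcal K(N,m+1,a)+\mathcal K(N,m,a(k)).$$
For $I\subseteq\{m+1,\dots,m+N-1\}$, let $\beta_I$ be the contraction of $\mathrm{vol}$ with the $v_s$, $s\in I$. By (7), $\mathcal K_k$ has the $S$-basis
$$w^a\beta_I,\qquad w^{a(k)}\,i_m\beta_I,$$
and we have $\mathcal K_0=\mathcal K(N,m,a)$ and $\mathcal K_N=\mathcal K(N,m+1,a)$.

Define $\rho$ on $\mathcal K_{k-1}$ by setting $dw_k=0$ and taking the coefficient of $w_k^{a_k+m+1}$. This is a chain map to forms in the other $N-1$ variables.

Contracting $dw_k$ with $v_s$ produces $w_k^{s+1}$. So $\rho$ kills $Sw^a\beta_I$, while
$$\rho\big(F\,w^{a(k-1)}i_m\beta_I\big)=\pm F|_{w_k=0}\;w^{\bar a}\,\bar\beta_I.$$
Here $\bar a$ is $a(k-1)$ with its $k$-th entry removed, and $\bar\beta_I$ is the analogue of $\beta_I$ in the remaining variables. Comparing bases gives an exact sequence of complexes
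$$0\to\mathcal K_k\to\mathcal K_{k-1}\xrightarrow{\ \rho\ }\mathcal K(N-1,m+1,\bar a)\to0.$$
By induction on $N$, the last term has cohomology only in degree $N-1$. So if $\mathcal K_{k-1}$ has cohomology only in degree $N$, the same holds for $\mathcal K_k$. This proves the claim.

Finally, take $m=1$ and $a=0$. By Cartan's formula, the top cohomology is $Q_N\cdot\mathrm{vol}$. The term in degree $N-k$ is
$$S\,\mathrm{vol}\otimes\textstyle\bigwedge^k\langle v_1,\dots,v_N\rangle,$$
and each $v_s$ is $\mathfrak S_N$-invariant of degree $s$. Taking the equivariant Euler characteristic in each degree proves the proposition. ∎

### 6.3. Conclusion

By Proposition 4, the Hilbert series of $Q_N^{\mathfrak S_r\times\mathfrak S_{N-r}}$ is
$$\frac{\prod_{s=1}^N(1-q^s)}{\prod_{s=1}^r(1-q^s)\prod_{s=1}^{N-r}(1-q^s)}=\binom Nr_q.$$
Its $q^j$ coefficient counts the partitions of $j$ into at most $r$ parts, each at most $N-r$.

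In (6), put $r=i-j$, so that $N-r=g-i$. Pad each partition with zeros to length $r$ and add $1$ to every part. This gives exactly the partitions of $i$ into $i-j$ parts, each at most $g+1-i$, and proves Theorem C. ∎
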